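\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\sj}{\mathsf j}
\newcommand{\sa}{\mathsf a}
\newcommand{\sM}{\mathsf M}
\newcommand{\sH}{\mathsf H}
\newcommand{\bq}{\mathbf q}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title{Thermal Quantum Fields in 1+1 Space-time Dimensions:\\
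Uniqueness of the KMS State and Return to Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $P(\phi)_2$ model without cut-offs has exactly one KMS state at each positive temperature, for every polynomial of degree at least four which is bounded from below. Apart from the simple eigenvalue $0$, the Liouvillean has purely absolutely continuous spectrum. Time correlations of smooth local observables are $O(|t|^{-\kappa})$ for all $\kappa<1/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

The $P(\phi)_2$ model at positive temperature goes back to H\o egh-Krohn \cite{HK}. G\'erard and J\"akel \cite{GeJ1} placed it in the framework of local operator algebras. Their main theorem states that the spatially cut-off equilibrium states $\omega_l$ converge on the $C^*$-algebra $\cA$ of local observables. The limit $\omega_\beta$ is a locally normal, translation invariant KMS state for the limiting dynamics $\tau$, and it clusters in space. The relativistic KMS condition was verified later \cite{GeJ2,JR}.

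This leaves two questions. The first is whether there are KMS states which do not arise from the particular family $\{\omega_l\}$. Uniqueness for all temperatures and couplings is listed as an open problem by J\"akel and Robl \cite[Section 4]{JR}. The second is whether correlations decay in \emph{time}. The closest result we know is due to J\"akel, Narnhofer and Wreszinski \cite{JNW}. It gives weak asymptotic abelianness for certain states arbitrarily close to $\omega_\beta$, but not for $\omega_\beta$ itself. General theorems of Doyon \cite{Do} and of Ampelogiannis and Doyon \cite{AD} give ergodicity along almost every space-time ray, but say nothing about a prescribed ray such as the time axis.

We answer both questions. Let $P$ be bounded from below with $\deg P\ge4$, and let $\beta>0$ be arbitrary.
\begin{itemize}
\item[--] $\omega_\beta$ is the \emph{only} $(\tau,\beta)$-KMS state on $\cA$ (Theorem \ref{unique}). No translation invariance, moment bound or growth condition is assumed. For $\deg P\le2$ the statement is false.
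\item[--] Spatial clustering is exponential, uniformly in the observables and in the size of their localization regions (Theorem \ref{cluster}).
\item[--] The Liouvillean of $\omega_\beta$ is \emph{purely absolutely continuous} on the orthogonal complement of the KMS vector. Hence every state $\psi$ which is normal with respect to $\omega_\beta$ \emph{returns to equilibrium}: $\psi(\tau_t(B))\to\omega_\beta(B)$ as $|t|\to\infty$. For smooth local observables,
\[
\omega_\beta(A\tau_t(B))-\omega_\beta(A)\omega_\beta(B)=O(|t|^{-\kappa})\quad\text{for all }\kappa<1/2
\]
(Theorem \ref{return}).
\end{itemize}
The exponent $1/2$ is that of the free massive field. We do not determine the exact rate in the presence of interaction.

Here is an outline of the method. For spin chains, uniqueness follows from the boundedness of the surface energy \cite{Ar2}; see \cite{FVV} for a related use of energy-entropy inequalities. For a quantum field the surface energy is unbounded, and it has to be controlled in a state about which nothing is known except the KMS condition. We take several copies of the field and exchange two of them inside an interval by a position dependent rotation. Such rotations, and local exchanges of two copies, were used to construct soliton states by Fr\"ohlich \cite{Fr} and Schlingemann \cite{Sch}. The plain rotation costs infinite energy, so we add a correction of order $-1$.

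Exchanging the field with a hotter free field would extract work from any region of very high energy, and the KMS condition forbids this. Since $P$ grows faster than quadratically, one obtains a universal bound on the local energy. It is a quantum analogue of the Keller--Osserman bound for $\Delta u=u^3$, and we prove it by an iteration familiar from elliptic regularity theory. Exchanging two KMS states then costs a bounded amount of energy, however long the interval, and uniqueness follows.

The idea of turning spatial into temporal clustering by means of boosts is due to Narnhofer and Thirring \cite{NT} and underlies \cite{JNW}. The obstacle is that $\omega_\beta$ is not boost invariant. We show that $\omega_\beta$ and its image under a boost of rapidity $v$ cannot be told apart on intervals much shorter than $v^{-2}$. The same boost displaces $\tau_t(B)$ by about $vt$. Thus correlations at time $t$ hardly change under translations much smaller than $|t|^{1/2}$, and spatial clustering forces them to be small.

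\subsection{Content of this paper}

Section \ref{s2} fixes the notation and lists the results taken from the literature. Local rotations of finite energy are constructed in Section \ref{s3}. In Section \ref{s4} we approximate an arbitrary KMS state by states of finite local energy and prove the universal energy bound. Uniqueness is proved in Section \ref{s5}. Section \ref{s6} contains the uniform spatial clustering, and is the only place where Euclidean methods enter. Return to equilibrium is proved in Section \ref{s7}. Estimates on Wick polynomials are collected in Appendix \ref{sA}, and a lemma from modular theory is proved in Appendix \ref{sB}.

\section{The model and its KMS states}\label{s2}

In this section we recall the facts about the model that we use. Throughout, $P$ has degree $2n\ge4$ and leading coefficient $\lambda>0$. Constants $C$ may change from line to line, and may depend on $P$, $\beta$ and the mass $m>0$.

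\subsection{Local algebras and dynamics}

Let $\cF$ be the Fock space over $L^2(\rr)$, with time-zero fields $\phi,\pi$. We set $D=-\ii\partial_x$, $\epsilon=(D^2+m^2)^{1/2}$, $H_0=\dd\Gamma(\epsilon)$, $\Pi=\dd\Gamma(D)$ and $N=\dd\Gamma(1)$. For a bounded open interval $I$, let $\cR(I)$ be the von Neumann algebra generated by the Weyl operators $\e^{\ii\phi(f)}\e^{\ii\pi(g)}$ with real $f,g\in C_0^\infty(I)$. We write $\cR_r=\cR(]-r,r[)$, and $\cA$ is the norm closure of $\bigcup_r\cR_r$. Space translations are $\alpha_x=\mathrm{Ad}\,\e^{-\ii x\Pi}$.

\begin{itemize}
\item[(F1)] \emph{Duality} \cite{Ar1}. The commutant $\cR(I)'$ is generated by the Weyl operators whose test functions are supported outside $\overline I$.
\item[(F2)] \emph{Dynamics} \cite{GJ,Ro1,DG}. The sum $H_l=H_0+\int_{-l}^l\wick{P(\phi(x))}\,\dd x$ is essentially selfadjoint and bounded from below. For large $c$, the operators $H_0^{1/2}(H_l+c)^{-1/2}$ and $N^k(H_l+c)^{-k}$, $k\in\mathbb N$, are bounded. The dynamics $\tau_t$ equals $\mathrm{Ad}\,\e^{\ii tH_l}$ on $\cR_r$ if $l>r+|t|$. It maps $\cR_r$ into $\cR_{r+|t|}$ and commutes with $\alpha_x$. We put $\tau_{(t,x)}=\tau_t\alpha_x$.
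\item[(F3)] \emph{Lorentz covariance} \cite{CJ,Ro2}. The translations extend to an action of the connected Poincar\'e group on $\cA$. On each $\cR(I)$ the automorphisms are unitarily implemented and depend strongly continuously on the group element. The boosts $\gamma_v$ satisfy
\[
\gamma_v\tau_{(t,x)}\gamma_{-v}=\tau_{(t\cosh v+x\sinh v,\;x\cosh v+t\sinh v)},
\]
and $\gamma_v(\cR_r)\subset\cR_{2r}$ for $|v|\le1/2$.
\end{itemize}

In \cite{GeJ1} the model is set up in the Araki--Woods representation. The local algebras there are canonically isomorphic to ours \cite[Lemma 6.3]{GeJ1}. By Trotter's formula the isomorphism intertwines the dynamics, after a Wick re-ordering which does not change the leading term of $P$ \cite[Remark 5.2]{GeJ1}. We therefore regard the states $\omega_l$ and $\omega_\beta=\lim_l\omega_l$ of \cite[Theorem 6.6]{GeJ1} as states on $\cA$.

\subsection{KMS states}

Let $b=(b_0,b_1)\in\rr^2$. A state $\omega$ on $\cA$ is a \emph{$b$-KMS state} if, for all $A,B\in\cA$, the functions $\omega(A\tau_{tb}(B))$ and $\omega(\tau_{tb}(B)A)$ are the values at $t$ and $t+\ii$ of a bounded continuous function on $\{0\le\mathrm{Im}\,z\le1\}$ which is holomorphic in the interior. The $(\tau,\beta)$-KMS states correspond to $b=(\beta,0)$. In view of Section \ref{s7} we allow all $b$ in
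\[
\mathbb B=\{b\mid\beta\le b_0\le2\beta,\ |b_1|\le b_0/2\}.
\]
Every KMS state is normal on each $\cR(I)$ \cite{TW}. Its GNS vector $\Omega$ is separating for the weak closure $\cM$ of $\cA$, and the modular operator is $\e^{-K}$, where $\e^{\ii tK}A\Omega=\tau_{tb}(A)\Omega$. If $\cM$ is a factor, then $\omega$ is an extremal KMS state \cite[Section 5.3]{BR}. We omit the GNS representation from the notation.

\subsection{Wick polynomials}

We work with $d\le3$ copies of the field on $\cF^{\otimes d}$. Then $\phi,\pi$ have $d$ components, and $H_0$, $N$ denote sums over the copies. A positive normal functional $\rho$ on $\mathcal B(\cF^{\otimes d})$ is called \emph{tame} if $\rho(H_0+N^{2n})<\infty$. Identities and inequalities between Wick polynomials are understood in all tame states.

Classical Cauchy data $(\phi,\pi)\in H^1\oplus L^2$ are parametrized by $z=2^{-1/2}(\epsilon^{1/2}\phi+\ii\epsilon^{-1/2}\pi)$. For a polynomial $F$ in the data, $\wick F$ is obtained by replacing $z,\bar z$ by $a,a^*$ in normal order. Two kinds of polynomials will occur.

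A real quadratic form $q=(z,hz)+\mathrm{Re}\,(z,w\bar z)$ is \emph{admissible} if $|q|\le\gamma\,(z,\epsilon z)$ for some $\gamma$ and the symmetric \emph{pair kernel} $w$ is Hilbert--Schmidt. We write $\|q\|$ for the least such $\gamma$, and $\|q\|_{\rm HS}=\|w\|_{\rm HS}$. Let $f$ be a smooth function with values in the real symmetric $d\times d$ matrices, with $f'$ of compact support. By Lemma \ref{quad} the forms
\[
e(f)=\tfrac12\int(\pi\cdot f\pi+\phi'\cdot f\phi'+m^2\phi\cdot f\phi)\,\dd x,\qquad p(f)=-\int\pi\cdot f\phi'\,\dd x
\]
are admissible. Note that $\wick{e(1)}=H_0$ and $\wick{p(1)}=\Pi$.

Let $I_0=[-3,3]$. A \emph{potential} is a finite sum of terms
\[
\int f(x)\prod_{j=1}^k(\mu_j*\phi_{i_j})(x)\,\dd x,\qquad 0\le k\le2n.
\]
Here the \emph{coefficient} $f$ is real and bounded with support in $I_0$, and the $\mu_j$ are real measures of total variation at most $1$ with $\supp f-\supp\mu_j\subset I_0$. The Wick kernels of a potential are square integrable.

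A \emph{test polynomial} is the sum of an admissible form and a potential. By Lemmas \ref{quad} and \ref{nelson} we can choose $c$ such that, for every test polynomial $F$,
\begin{equation}\label{Hstar}
H_*:=H_0+\sum_i\int_{I_0}\wick{\phi_i^{2n}}\,\dd x+c\ \ge\ \tfrac12H_0+1,\qquad \pm\wick F\le C_FH_* .
\end{equation}
The constant $C_F$ depends only on $\|q\|$, $\|q\|_{\rm HS}$ and the number and size of the coefficients.

Finally we fix an even function $0\le\zeta\in C_0^\infty(]-1,1[)$ with integral $1$, and set $\zeta_\eta=\eta^{-1}\zeta(\cdot/\eta)$.

\section{Local rotations of finite energy}\label{s3}

In this section we construct unitaries which rotate the $d$ copies into each other inside an interval and act trivially outside a slightly larger one.

\subsection{Construction}

Fix a real antisymmetric $d\times d$ matrix $\sj$. Fix also a smooth function $0\le\vartheta\le1$ which equals $1$ on $]-\infty,1/3]$ and $0$ on $[2/3,\infty[$. For $r\ge1$ and $0<\delta\le\delta_0$, with $\delta_0\le1/2$ small, set
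\[
\theta(x)=\vartheta\bigl((|x|-r)/\delta\bigr),\qquad\eta=\delta^5 .
\]
A quantity is \emph{moderate} if it is $O(\delta^{-\nu})$ for some $\nu$, uniformly in $r$.

Let $G$ be the odd function supported in $[-\eta,\eta]$ whose derivative is the Dirac measure minus $\zeta_\eta$. We use the same letter for convolution with $G$. We have $\|G\|_1\le\eta$ and $\hat G(k)=(1-\hat\zeta(\eta k))/(\ii k)=O(\langle k\rangle^{-1})$. Define
\[
R=\e^{\theta\sj},\qquad Q=-\tfrac12\,\sj\,\theta'G,\qquad M=R(1+Q).
\]
On the Sobolev spaces $H^s$, $|s|\le1$, the norm of $R$ is $O(\delta^{-1})$, and the norms of $Q$ and $Q^*$ are $O(\delta^3)$. Hence $M^{*-1}=R(1+Q^*)^{-1}$ exists, and
\[
\sM(\phi,\pi)=(M\phi,M^{*-1}\pi)
\]
is symplectic. Both $M$ and $M^{*-1}$ commute with the indicator functions of the two \emph{layers} $J_\pm=\pm[r+\delta/4,r+3\delta/4]$, and they equal $R$ outside the layers. In the variable $z$,
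\[
\sM z=u_+z+u_-\bar z,\qquad u_\pm=\tfrac12\bigl(\epsilon^{1/2}M\epsilon^{-1/2}\pm\epsilon^{-1/2}M^{*-1}\epsilon^{1/2}\bigr).
\]
The operators $u_\pm$ and $\epsilon^{1/2}u_\pm\epsilon^{-1/2}$ have moderate norms. The purpose of $Q$ is the following cancellation.

\begin{lemma}\label{HS}
The operator $\epsilon u_-$ has moderate Hilbert--Schmidt norm. The same holds if $\theta$ is replaced by one of the one-sided functions $\vartheta((\pm x-r)/\delta)$.
\end{lemma}

\begin{proof}
Write $A\equiv B$ if $A-B$ has moderate Hilbert--Schmidt norm on $H^s$ for all $|s|\le1$. This relation is preserved by taking adjoints, and by multiplication with operators of moderate norm on these spaces. By Peetre's inequality, $A\equiv0$ if its kernel in momentum space is bounded by $\langle k-k'\rangle|\hat f(k-k')|g(k')$, where $f\in\{R',\theta'\}$ and $\|g\|_2$ is moderate. Now
\begin{align*}
|\epsilon(k)-\epsilon(k')-(k-k')\sgn k'|&\le C|k-k'|\langle k-k'\rangle\langle k'\rangle^{-1},\\
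|\epsilon(k)\hat G(k')+\ii\sgn k'|&\le C\langle k-k'\rangle\langle k'\rangle^{-1}+|\hat\zeta(\eta k')|.
\end{align*}
Therefore
\[
E:=R^*\epsilon R-\epsilon\equiv-\ii\,\sj\,\theta'\sgn D,\qquad\epsilon Q\equiv\tfrac\ii2\,\sj\,\theta'\sgn D\equiv-\tfrac12E .
\]
In particular $E$ and $\epsilon Q$ have moderate norms. Since $E=E^*$, we also have $Q^*\epsilon\equiv-\frac12E$. Using $Q\equiv0$ we find
\[
M^*\epsilon M-\epsilon=(1+Q^*)(\epsilon+E)(1+Q)-\epsilon\equiv E+\epsilon Q+Q^*\epsilon\equiv0 .
\]
It remains to note that $2\epsilon u_-=\epsilon^{1/2}M^{*-1}(M^*\epsilon M-\epsilon)\epsilon^{-1/2}$.
\end{proof}

In particular $u_-$ is Hilbert--Schmidt. By Shale's theorem \cite{Sh} there is a unitary $U$ on $\cF^{\otimes d}$ with $U^*(\phi,\pi)U=\sM(\phi,\pi)$.

\begin{proposition}\label{U}
\leavevmode
\begin{itemize}
\item[\rm(i)] $U\in\cR_{r+3\delta/4}^{\otimes d}$, and $\mathrm{Ad}\,U^*$ acts on $\cR_r^{\otimes d}$ as the rotation $\e^\sj$ of the fields.
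\item[\rm(ii)] If $\rho$ is tame, so is $\rho(U^*\cdot U)$.
\item[\rm(iii)] Let $q=e(\sa)$ or $q=p(\sa)$, with a constant symmetric matrix $\sa$. Then $q\circ\sM$ is admissible and $\|q\circ\sM\|_{\rm HS}$ is moderate, also for one-sided $\theta$. The difference $U^*\wick qU-\wick{q\circ\sM}$ is a moderate constant.
\item[\rm(iv)] There are functions $c_i$ of moderate size, supported in $\supp\theta'$, such that
\[
U^*\int_{-l}^l\wick{\phi_i^k}\,\dd x\;U=\sum_{j\le k/2}\frac{k!}{2^jj!(k-2j)!}\int_{-l}^lc_i^{\,j}\;\wick{(M\phi)_i^{k-2j}}\,\dd x .
\]
On $J_\pm$ they depend only on $\delta$ and $x\mp r$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from (F1). For a Hermitian Fourier multiplier $h$ with $|h|\le C\epsilon$, the commutation relations give
\[
U^*\dd\Gamma(h)U=\wick{(\sM z,h\,\sM z)}+\Tr u_-^*hu_- .
\]
The pair kernel on the right is the symmetrization of $2u_+^*hu_-$, so (iii) follows from Lemma \ref{HS}. In particular $U^*H_0U$ is form bounded by $H_0+1$. Taking $h=1$, we see that $U^*NU$ is $N$-bounded and changes the particle number by at most two. Its $n$-th power is therefore $N^n$-bounded, which proves (ii).

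For (iv), mollify the fields and change the Wick ordering from the covariance $C_{\rm vac}=(2\epsilon)^{-1}$ to $MC_{\rm vac}M^*$. The difference of the two covariances has a continuous kernel. Indeed, one part of it is $(R(x)R(y)^*-1)C_{\rm vac}(x-y)$, which tends to zero at the diagonal because the singularity of $C_{\rm vac}$ is logarithmic. The other terms contain a factor $\theta'$ and one of the bounded continuous functions $G*C_{\rm vac}$, $G*G*C_{\rm vac}$. Let $c_i(x)$ be the $ii$ entry of this kernel at $(x,x)$. When the mollifier is removed the Wick kernels converge in $L^2$, since $M^*$ is bounded on $H^{-1/2}$.
\end{proof}

\subsection{Action on the energy}

In this subsection $1\le r\le2$. For forms depending on $r$ and $\delta$ we write $A\lesssim B$ if
\[
A\le B+C\delta H_*+C\delta^{-\nu}
\]
with $C,\nu$ independent of $r,\delta$. We write $A\approx B$ if $A\lesssim B\lesssim A$.

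Let $F$ be a potential with a bounded number of terms and moderate coefficients. Lemma \ref{nelson}, applied to $\sum_i\int_{I_0}\phi_i^{2n}\pm(C\delta)^{-1}F$, gives
\begin{align}
\wick F&\approx0\quad\text{if the coefficients of degree $2n$ are $O(\delta)$},\label{neg}\\
\wick F&\gtrsim0\quad\text{if the part of degree $2n$ is nonnegative}.\label{pos}
\end{align}
Since $2n\ge4$, (\ref{neg}) covers all quadratic potentials with moderate coefficients. This is where the hypothesis on the degree is essential.

\begin{lemma}\label{action}
For a constant symmetric matrix $\sa$,
\[
U^*\wick{e(\sa)}U\approx\wick{e(R^*\sa R)},\qquad U^*\wick{p(\sa)}U\approx\wick{p(R^*\sa R)}.
\]
Moreover $U^*\int_{I_0}\wick{\phi_i^{2n}}\,U\approx\int_{I_0}\wick{(R\phi)_i^{2n}}$, and $U^*\int_{I_0}\wick{\phi_i^k}\,U\approx0$ for $k<2n$.
\end{lemma}

\begin{proof}
We have $M\phi=R\phi-\frac12\eta\theta'R\sj\,(\eta^{-1}G*\phi)$ and $\eta\theta'=O(\delta^4)$. So the last two claims follow from Proposition \ref{U} (iv) and (\ref{neg}).

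Replacing $M$ and $M^{*-1}$ by $R$ changes $e(\sa)\circ\sM$ by a form of norm $O(\delta)$. Also $(R\phi)'=R(\phi'+\theta'\sj\phi)$ and $\|\phi-\zeta_\eta*\phi\|_2\le\eta\|\phi'\|_2$. Hence
\[
e(\sa)\circ\sM=e(R^*\sa R)+\int\xi\cdot f(\zeta_\eta*\phi)\,\dd x+\int\phi\cdot\tilde f\phi\,\dd x+q,\qquad\|q\|=O(\delta).
\]
Here $\xi=\phi'$, and $f,\tilde f$ are matrix functions supported in the layers, with moderate derivatives of every order. The same formula holds for $p(\sa)$, with $\xi=\pi$.

The pair kernel of the first integral is bounded by $C\langle k+k'\rangle^{1/2}|\hat f(k+k')\hat\zeta(\eta k')|$ before symmetrization. That of the second is bounded by $C|\hat{\tilde f}(k+k')|(\epsilon(k)\epsilon(k'))^{-1/2}$. So all terms other than $q$ have pair kernels of moderate Hilbert--Schmidt norm, and the same is then true of $q$. Lemma \ref{quad} (i) gives $\wick q\approx0$. The second integral is $\approx0$ by (\ref{neg}).

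For the first integral put $\chi=f(\zeta_\eta*\phi)$, and split $\xi=\xi^++\xi^-$ into creation and annihilation parts. Then $\wick{\xi\cdot\chi}=\xi^+\cdot\chi+\chi\cdot\xi^-$ and $\int\xi^+\cdot\xi^-\le H_0$. By the Cauchy--Schwarz inequality,
\[
\pm\int\wick{\xi\cdot\chi}\,\dd x\le\delta H_0+\delta^{-1}\int\chi\cdot\chi\,\dd x .
\]
Up to a moderate constant, the last term is a Wick ordered quadratic potential. It is therefore $\approx0$.
\end{proof}

\section{A universal bound on the local energy}\label{s4}

In this section we show that the KMS condition alone controls the local energy. For $d=2$ we always choose $\sj$ such that
\begin{equation}\label{two}
R\phi=(\mathsf c\phi_1-\mathsf s\phi_2,\ \mathsf s\phi_1+\mathsf c\phi_2),\qquad\mathsf c=\cos\tfrac{\pi\theta}2,\quad\mathsf s=\sin\tfrac{\pi\theta}2 .
\end{equation}
Then $U^*(1\otimes X)U=X\otimes1$ for $X\in\cR_r$.

\subsection{Approximation by states of finite local energy}

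A KMS state is not known in advance to have finite local energy. We therefore work with the following substitutes.

\begin{definition}
Let $\omega$ be a $b$-KMS state. An \emph{approximant of $\omega$ on $I$} is a state $\psi=\omega(A^*\cdot A)$, with $A$ local, such that
\[
\|A\|\le2,\qquad\|KA\Omega\|\le1,
\]
and such that $\psi$ agrees on $\cR(I)$ with a tame state.
\end{definition}

\begin{lemma}\label{approx}
Let $b\in\mathbb B$ and let $I$ be bounded. Every $b$-KMS state is a norm limit of approximants on $I$.
\end{lemma}

\begin{proof}
Take $d=2$ and $\delta=\delta_0$. Let $\Theta_r(Y)$ be the partial expectation of $U^*(1\otimes Y)U$ in the Fock vacuum of the second copy. The map $\Theta_r\colon\mathcal B(\cF)\to\cR_{r+1}$ is normal, positive and unital, and
\[
X\Theta_r(Y)=\Theta_r(XY)\quad\text{for }X\in\cR_r .
\]
If $\rho$ is tame, then $\rho\circ\Theta_r$ is tame by Proposition \ref{U} (ii).

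Let $I\subset\,]-r_0,r_0[$ with $r_0\ge1$. Put $r=r_0+1+3\beta$, $l=r+1$ and $S_t=\e^{-\ii tb_0H_l}\e^{\ii tb_1\Pi}$. Choose finite rank projections $E_j\uparrow1$ with ranges in $C^\infty(H_l)$, and set
\[
A_j=\int\zeta(t)\,\tau_{tb}(\Theta_r(E_j))\,\dd t .
\]
These are local contractions, and $A_j\Omega=\hat\zeta(K)\Theta_r(E_j)\Omega$. Local normality gives $\Theta_r(E_j)\Omega\to\Omega$. Hence $A_j\Omega\to\Omega$ and $KA_j\Omega\to0$.

For $X\in\cR_{r_0+1}$ and $|t|\le1$ we have $\tau_{-tb}(X)=S_tXS_t^*\in\cR_r$. Therefore
\[
\|X\tau_{tb}(\Theta_r(E_j))\|=\|\Theta_r(\tau_{-tb}(X)E_j)\|\le\|XS_t^*E_j\|_{\rm HS}.
\]
It follows that $\psi_j=\omega(A_j^*\cdot A_j)$ is dominated on $\cR_{r_0+1}$ by the functional $\rho_j$ with density $\int\zeta(t)S_t^*E_jS_t\,\dd t$. This functional is tame by (F2). Thus $\psi_j\circ\Theta_{r_0}\le\rho_j\circ\Theta_{r_0}$ is tame, and it agrees with $\psi_j$ on $\cR_{r_0}$. It remains to normalize $A_j$.
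\end{proof}

As an \emph{auxiliary system} we use the free field ($P=0$) in its quasi-free KMS state $\omega^\circ$ for $b=(\beta/4,0)$. Let $\bar n=(\e^{\beta\epsilon/4}-1)^{-1}$. Then $\omega^\circ$ is the Fock vacuum displaced by independent centered Gaussian data $(\phi,\pi)$ with covariances $\bar n/\epsilon$ and $\bar n\epsilon$. These data are smooth. Multiplying them by a smooth cutoff equal to $1$ on $I$, we obtain a tame mixture of coherent states which agrees with $\omega^\circ$ on $\cR(I)$. So $\omega^\circ$ is an approximant of itself on every bounded interval, with $A=1$.

\subsection{Energy balance}

For $i=1,\dots,d$ let $\omega_i$ be either a $b^i$-KMS state with $b^i\in\mathbb B$, or the auxiliary state. Let $\psi_i=\omega_i(A_i^*\cdot A_i)$ be an approximant, and let $\rho_i$ be \emph{any} tame state which agrees with $\psi_i$ on $\cR_{r+\delta}$. For $l>r+\delta$ put
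\begin{equation}\label{work}
\sH=\sum_i(b_0^iH_{l,i}-b_1^i\Pi_i),\qquad\cW=(\otimes_i\rho_i)(U^*\sH U-\sH),
\end{equation}
where $H_{l,i}=H_{0,i}$ for an auxiliary copy.

\begin{lemma}\label{balance}
There is a numerical constant $C$ such that $\cW\ge-C$ and, for $B\in\cR_r^{\otimes d}$ and $\Lambda\ge1$,
\[
(\otimes_i\psi_i)(U^*B^*BU)^{1/2}\le C\e^{2\Lambda}(\otimes_i\omega_i)(B^*B)^{1/2}+\|B\|\Bigl(\frac{\cW+C}\Lambda\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
By local normality, $U$ acts on the tensor product of the GNS spaces. There we set $K=\sum_iK_i$, $\Omega=\otimes_i\Omega_i$, $A=\otimes_iA_i$ and $\Psi=A\Omega$. Let $\mu$ be the spectral measure of $K$ in the vector $U\Psi$. Since $\e^{-K}$ is the modular operator,
\begin{equation}\label{negpart}
\int\e^{-s}\,\dd\mu(s)=\|(UA)^*\Omega\|^2\le4^d .
\end{equation}
Let $U_t=\e^{\ii tK}U\e^{-\ii tK}$. Since $\Psi\in\mathcal D(K)$,
\[
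\int\e^{\ii ts}\,\dd\mu(s)=(\Psi,U^*U_t\e^{\ii tK}\Psi)=(\Psi,U^*U_t\Psi)+\ii t(\Psi,K\Psi)+o(t).
\]
For small $t$ we have $U_t=S_t^*US_t\in\cR_{r+\delta}^{\otimes d}$, where $S_t=\otimes_i\e^{-\ii tb_0^iH_{l,i}}\e^{\ii tb_1^i\Pi_i}$. So the first term on the right equals $(S_tU\chi,US_t\chi)$, where $\chi$ is a purification of $\otimes_i\rho_i$.

Both $\chi$ and $U\chi$ lie in the form domains of all $H_{l,i}$ and $\Pi_i$. For such a vector $\xi$ the spectral theorem gives
\[
\|(S_t-1)\xi\|^2=o(t),\qquad(\xi,(S_t-1)\xi)=-\ii t(\xi,\sH\xi)+o(t).
\]
Hence $(S_tU\chi,US_t\chi)=1+\ii t\cW+o(t)$. Integrating the imaginary part in $t$, we obtain
\[
\lim_{t\to0}\int\frac{2(1-\cos ts)}{t^2s}\,\dd\mu(s)=\cW+(\Psi,K\Psi)\le\cW+d .
\]
We use Fatou's lemma for $s>0$, and dominated convergence with (\ref{negpart}) for $s<0$. This gives $\int|s|\,\dd\mu\le\cW+C$. Both claims follow, the second from Lemma \ref{modular} with $Y=UA$.
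\end{proof}

\subsection{The bound}

\begin{proposition}\label{apriori}
There is a constant $C$, depending only on $m$, $P$ and $\beta$, with the following property. Let $b\in\mathbb B$, and let $\psi$ be an approximant on $]-3,3[$ of a $b$-KMS state. Then $\psi$ agrees on $\cR_1$ with a tame state $\rho$ such that $\rho(H_*)\le C$.
\end{proposition}

\begin{proof}
Let $\mathcal E(r)$ be the infimum of $\rho(H_*)$ over all tame states $\rho$ which agree with $\psi$ on $\cR_r$. This function is nondecreasing and finite for $r\le3$. We claim that
\begin{equation}\label{iter}
\mathcal E(r)\le C_1\delta\,\mathcal E(r+\delta)+C_1\delta^{-\nu},\qquad1\le r\le2,\quad0<\delta\le\delta_0 .
\end{equation}

Let $\rho$ be tame and agree with $\psi$ on $\cR_{r+\delta}$. Let $\sigma$ be the mixture of coherent states which agrees with $\omega^\circ$ on $\cR_3$. With the choice (\ref{two}), the state
\[
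\rho'(X)=(\rho\otimes\sigma)(U^*(1\otimes X)U)
\]
is tame and agrees with $\psi$ on $\cR_r$. Hence $\mathcal E(r)\le\rho'(H_*)$.

For numbers, let $\approx$ and $\lesssim$ refer to errors $C\delta\rho(H_*)+C\delta^{-\nu}$. In a Wick polynomial, the partial expectation in $\sigma$ replaces $(\phi_2,\pi_2)$ by centered classical random data with bounded moments. Put $\mathsf e=\rho(\wick{e(\mathsf s^2)})$ and $\mathsf p=\rho(\wick{p(\mathsf s^2)})$. Define $\cW$ by (\ref{work}) for $\rho\otimes\sigma$ and $l=3$. Lemma \ref{action} and (\ref{neg}) give
\begin{align*}
\rho'(H_0\pm\Pi)&\approx\mathsf e\pm\mathsf p,\\
\rho'(H_*)&\approx\mathsf e+\rho\Bigl(\int\mathsf s^{2n}\,\wick{\phi^{2n}}\,\dd x\Bigr),\\
-\cW&\approx(b_0-\beta/4)\,\mathsf e-b_1\mathsf p+b_0\lambda\,\rho\Bigl(\int(1-\mathsf c^{2n})\,\wick{\phi^{2n}}\,\dd x\Bigr).
\end{align*}
Since $H_0\pm\Pi\ge0$, the first line shows that $\mathsf e\gtrsim|\mathsf p|$. Let $c_0=\beta\min(1/4,\lambda)$. Then $b_0-\beta/4-c_0\ge|b_1|$ and $b_0\lambda(1-\mathsf c^{2n})\ge c_0\mathsf s^{2n}$. Together with (\ref{pos}) this yields
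\[
c_0\,\rho'(H_*)\lesssim-\cW .
\]
But $-\cW\le C$ by Lemma \ref{balance}. Taking the infimum over $\rho$ proves (\ref{iter}).

Fix $\delta_*\le\delta_0$ with $C_1\delta_*\le2^{-\nu-1}$. Apply (\ref{iter}) with $\delta=2^{-j}\delta_*$, $j=0,\dots,k-1$, starting from $r=1$. All radii stay below $2$, and
\[
\mathcal E(1)\le2^{-(\nu+1)k}\mathcal E(2)+2C_1\delta_*^{-\nu}.
\]
Letting $k\to\infty$ completes the proof.
\end{proof}

\section{Uniqueness of the KMS state}\label{s5}

In this section we compare two KMS states by exchanging them on a long interval.

\begin{proposition}\label{exchange}
Let $r\ge1$. To each approximant $\psi$ on $]-r-5,r+5[$ of a KMS state with parameter in $\mathbb B$, one can assign a vector $\bq(\psi)\in\rr^2$ with $|\bq(\psi)|\le Cr$ such that the following holds. If $\psi,\psi'$ are such approximants of a $b$-KMS state $\omega$ and a $b'$-KMS state $\omega'$, then
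\[
\psi'(B^*B)^{1/2}\le C\e^{2\Lambda}\omega(B^*B)^{1/2}+\|B\|\Bigl(\frac{C+(b-b')\cdot(\bq(\psi')-\bq(\psi))}\Lambda\Bigr)^{1/2}
\]
for all $B\in\cR_r$ and $\Lambda\ge1$. The constant $C$ depends only on $m$, $P$ and $\beta$.
\end{proposition}

\begin{proof}
The exchange of two fields has determinant $-1$, so we add the auxiliary system as a third copy. Choose $\sj$ with $\e^\sj(\phi_1,\phi_2,\phi_3)=(\phi_2,\phi_1,-\phi_3)$, and take $\delta=\delta_0$. Let $\rho_1,\rho_2,\rho_3$ be tame states which agree with $\psi,\psi',\omega^\circ$ on $\cR_{r+5}$.

Let $F$ be a test polynomial which depends only on the data in a compact subset of $]-1,1[$. Let $F^y$ be its translate by $y$, where $|y|\le r+2$. Proposition \ref{apriori} applies to $\psi\circ\alpha_y$ and $\psi'\circ\alpha_y$, and $\omega^\circ$ is translation invariant. By Lemma \ref{local} and (\ref{Hstar}),
\begin{equation}\label{cell}
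|(\rho_1\otimes\rho_2\otimes\rho_3)(\wick{F^y})|\le C\,C_F .
\end{equation}
Define
\[
\bq(\psi)=\Bigl(\rho_1\bigl(\wick{e(\theta)}+\textstyle\int\theta\,\wick{P(\phi)}\,\dd x\bigr),\ -\rho_1(\wick{p(\theta)})\Bigr).
\]
A partition of unity and Lemma \ref{local} show that this vector does not depend on the choice of $\rho_1$. By (\ref{cell}), $|\bq(\psi)|\le Cr$.

By Proposition \ref{U}, the form $U^*\sH U-\sH$ is a bounded constant plus the Wick quantization of the integral of a classical density. This density vanishes for $|x|>r+3\delta/4$. Between the layers it is the change under $\e^\sj$ of the density of $\sH$. The third copy does not contribute there, because its density is even. Subtracting $\theta$ times this change, we are left with a density supported in $J_+\cup J_-$. Thus
\[
\cW=(b-b')\cdot(\bq(\psi')-\bq(\psi))+(\rho_1\otimes\rho_2\otimes\rho_3)(\wick{F_+^{\,r}}+\wick{F_-^{-r}})+O(1).
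\]
The polynomials $F_\pm$ depend only on the data in $[-\delta,\delta]$. They are independent of $r$ and affine in $(b,b')$.

The quadratic part of $F_\pm$ is what the same subtraction produces from a one-sided function $\theta$. It is therefore admissible, by Proposition \ref{U} (iii) and Lemma \ref{quad} (ii). The rest of $F_\pm$ is a potential. So the two layer terms are bounded by (\ref{cell}).

Finally $U^*(B\otimes1\otimes1)U=1\otimes B\otimes1$, and the claim follows from Lemma \ref{balance}.
\end{proof}

\begin{theorem}[Uniqueness of the KMS state]\label{unique}
Let $P$ be bounded from below with $\deg P\ge4$, and let $\beta>0$. Then $\omega_\beta$ is the only $(\tau,\beta)$-KMS state on $\cA$, and it is a factor state.
\end{theorem}

\begin{proof}
Let $\omega,\omega'$ be any two $(\tau,\beta)$-KMS states. Apply Proposition \ref{exchange} with $b=b'$, and let $\psi'\to\omega'$ by Lemma \ref{approx}. Since the constants do not depend on $r$,
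\begin{equation}\label{abs}
\omega'(B^*B)^{1/2}\le C\e^{2\Lambda}\omega(B^*B)^{1/2}+C\Lambda^{-1/2}\|B\|,\qquad B\in\cA,\quad\Lambda\ge1 .
\end{equation}
Suppose that the von Neumann algebra of some KMS state has a central projection $Z\ne0,1$. The vectors $(1-Z)\Omega$ and $Z\Omega$, normalized, induce KMS states $\omega$ and $\omega'$. By Kaplansky's theorem, $Z$ is a strong limit of contractions $B\in\cA$. Then (\ref{abs}) gives $1\le C\Lambda^{-1/2}$ for all $\Lambda$, which is absurd.

So every KMS state is a factor state, hence extremal. A convex set all of whose points are extremal has at most one point.
\end{proof}

\begin{remark}
The condition on the degree is necessary; compare \cite{RST}. If $\deg P\le2$, then $u(x)=\exp((m^2+P'')^{1/2}x)$ is a static solution of the homogeneous field equation. The shift $\phi\mapsto\phi+u$ is locally implemented by Weyl operators, so it defines an automorphism of $\cA$. It commutes with $\tau$ and maps $\omega_\beta$ to a different KMS state.
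\end{remark}

\begin{remark}
The proof of (\ref{abs}) for $B\in\cR_r$ uses the dynamics only in a bounded region of space-time. It therefore applies to $\omega=\omega_{l_0}$ and $\omega'=\omega_l$, once $l\ge l_0$ are large compared with $r$. Hence the limit points of $\{\omega_l\}$ are locally normal, and the two-point functions of local observables are equicontinuous on bounded time intervals. By the Poisson formula for the strip, the KMS condition passes to the limit points. Together with uniqueness, this gives a second proof that $\omega_l$ converges to a KMS state. It avoids Lemma B.3 (ii) of the arXiv version of \cite{GeJ1}, which as stated fails for the functions $z^k$ on the unit disc.
\end{remark}

\section{Uniform spatial clustering}\label{s6}

In this section we extend the transfer matrix argument of \cite{HK,GeJ1} to all local observables. The $P(\phi)_2$ Hamiltonian $H_{\tt C}$ on the circle $S_\beta$ of length $\beta$ has compact resolvent. Its ground state $\Omega_{\tt C}$ is unique and has positive overlap with the Fock vacuum \cite[Proposition 5.4 and its proof]{GeJ1}. Let $m_\beta>0$ be the spectral gap of $H_{\tt C}$.

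\begin{theorem}[Uniform clustering]\label{cluster}
Let $X\in\cR(I_1)$, $Y\in\cR(I_2)$ and $s=\mathrm{dist}(I_1,I_2)>0$. Then
\[
|\omega_\beta(XY)-\omega_\beta(X)\omega_\beta(Y)|\le\e^{-m_\beta s}\|X\|\,\|Y\| .
\]
\end{theorem}

We use the setting of \cite[Sections 2--5]{GeJ1}, including its Wick ordering. Let $\mathbb E$ be the Gaussian expectation on $\mathcal S'(S_\beta\times\rr)$ with covariance $\mathcal C=(-\Delta+m^2)^{-1}$. Let $\mathcal V$ be the canonical contraction from the $L^2$-functions of the field on $[0,\beta/2]\times\rr$ into the Araki--Woods space. It satisfies
\[
(\mathcal VF_1,\mathcal VF_2)=\mathbb E(\overline{F_1^{\rm r}}F_2),\qquad\e^{\ii\phi(f)}\mathcal VF=\mathcal V(\e^{\ii\phi(0,f)}F),
\]
where ${\rm r}$ denotes time reflection. The state $\omega_l$ is induced by the vector
\begin{equation}\label{vector}
\mathcal V\exp\Bigl(-\int_0^{\beta/2}\!\!\int_{-l}^l\wick{P(\phi(t,x))}\,\dd x\,\dd t\Bigr).
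\end{equation}

We first express $\e^{\ii\pi(g)}$ on path space. Fix a smooth even function $\chi$ on $S_\beta$, equal to $1$ near $0$ and to $0$ near $\beta/2$. For real $g\in C_0^\infty(\rr)$ put $u=\chi\otimes g$ and $j=1_{[0,\beta/2]}(t)(-\Delta+m^2)u$.

\begin{lemma}\label{shift}
Let $F\in L^3$ depend only on the field in $[0,\beta/2]\times\rr$. Then
\[
\e^{\ii\pi(g)}\mathcal VF=\mathcal V\Bigl(F(\phi+u)\,\e^{-\phi(j)-\frac12\int uj}\Bigr).
\]
\end{lemma}

\begin{proof}
By the Cameron--Martin formula and H\"older's inequality, both sides are continuous in $F\in L^3$. So we may take $F=\wick{\e^{\phi(h)}}$, with $h\in L^2$ real and supported in $[0,\beta/2]\times\rr$. Let $L_0,\Omega_0$ be the free Liouvillean and the free KMS vector. Then $\mathcal VF$ is the exponential vector of
\[
\iota h=\int_0^{\beta/2}\e^{-tL_0}\phi(h(t,\cdot))\Omega_0\,\dd t,\qquad\text{and}\qquad(\iota h_1,\iota h_2)=\mathcal C(h_1^{\rm r},h_2).
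\]
Since $\phi(\epsilon^2g)\Omega_0=L_0^2\phi(g)\Omega_0$, integration by parts gives $\iota j=L_0\phi(g)\Omega_0=-\ii\pi(g)\Omega_0$.

Moreover $j+j^{\rm r}=(-\Delta+m^2)u$, so that $\int uh=\mathcal C(j,h)+(\iota j,\iota h)$. Using this also for $h=j$, we find
\[
F(\phi+u)\,\e^{-\phi(j)-\frac12\int uj}=\e^{(\iota j,\iota h)-\frac12\|\iota j\|^2}\,\wick{\e^{\phi(h-j)}} .
\]
After applying $\mathcal V$, this is the usual action of the Weyl operator $\e^{\ii\pi(g)}=\e^{a(\iota j)-a^*(\iota j)}$ on an exponential vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cluster}]
Adding a constant to $P$, we arrange that $H_{\tt C}\Omega_{\tt C}=0$. By translation invariance we may assume that $I_1$ lies to the left of $-s/2$ and $I_2$ to the right of $s/2$. By local normality and Kaplansky's theorem we may assume that $X$ and $Y$ are linear combinations of Weyl operators.

For $W=\e^{\ii\phi(f)}\e^{\ii\pi(g)}$ define
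\[
\widehat W=\exp\Bigl(\ii\phi(0,f)-\phi(j)-\tfrac12\int uj-\int_0^{\beta/2}\!\!\int\bigl(\wick{P(\phi+u)}-\wick{P(\phi)}\bigr)\dd x\,\dd t\Bigr),
\]
and extend this map linearly. The function $\widehat W$ depends only on the field over $\supp f\cup\supp g$, and $\widehat{XY}=\widehat X\widehat Y$. Let $V_I$ be the integral of $\wick{P(\phi)}$ over $S_\beta\times I$, and let $Z_l=\mathbb E\,\e^{-V_{[-l,l]}}$. Lemma \ref{shift}, applied to (\ref{vector}), gives for large $l$
\begin{equation}\label{eucl}
Z_l\,\omega_l(XY)=\mathbb E\bigl(\widehat X\widehat Y\e^{-V_{[-l,l]}}\bigr).
\end{equation}

Let $\eta_Y$ be the conditional expectation of $\widehat Y\e^{-V_{[s/2,l]}}\in L^2$ given the field on the circle $x=s/2$. Let $\xi_X$ be the complex conjugate of the corresponding function on the left. The Markov property in $x$ and the Feynman--Kac--Nelson formula for $H_{\tt C}$ turn (\ref{eucl}) into
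\[
Z_l\,\omega_l(XY)=(\xi_X,\e^{-sH_{\tt C}}\eta_Y).
\]

Let $\sharp$ be the isometric antilinear automorphism given by space reflection combined with time reversal. Thus $W^\sharp=\e^{-\ii\phi(f(-\cdot))}\e^{\ii\pi(g(-\cdot))}$, and $\widehat{W^\sharp}$ is the complex conjugate of the mirror image of $\widehat W$. Put $Y_0=\alpha_{-s/2}(Y)$. The Markov property and (\ref{eucl}) give
\[
\|\eta_Y\|^2=Z_{l-s/2}\,\omega_{l-s/2}(Y_0^\sharp Y_0)\le Z_{l-s/2}\|Y\|^2 ,
\]
and likewise for $\xi_X$. Hence
\[
|Z_l\,\omega_l(XY)-(\xi_X,\Omega_{\tt C})(\Omega_{\tt C},\eta_Y)|\le Z_{l-s/2}\,\e^{-m_\beta s}\|X\|\,\|Y\| .
\]

As $l\to\infty$ we have $\xi_1=\eta_1\to c\,\Omega_{\tt C}$ with $c>0$, and $Z_l\to c^2$. Taking $Y=1$ or $X=1$ above, we see that $(\xi_X,\Omega_{\tt C})\to c\,\omega_\beta(X)$ and $(\Omega_{\tt C},\eta_Y)\to c\,\omega_\beta(Y)$. The theorem follows.
\end{proof}

\section{Return to equilibrium}\label{s7}

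In this section $\omega=\omega_\beta$, with GNS vector $\Omega$ and Liouvillean $L=K/\beta$. Let $\cA_\infty$ be the $*$-algebra of \emph{smooth local observables}, that is, of the local elements whose orbit under the Poincar\'e group is $C^\infty$ in norm. Averaging over the group and using (F3), one sees that $\cA_\infty\Omega$ is dense.

For $X\in\cA_\infty$ we denote by $\partial_0X$, $\partial_1X$ and $\partial_\gamma X$ the derivatives at $0$ of $\tau_t(X)$, $\alpha_x(X)$ and $\gamma_v(X)$. By (F3),
\begin{equation}\label{comm}
\partial_\gamma\tau_{(t,x)}(X)=\tau_{(t,x)}(\partial_\gamma X+t\,\partial_1X+x\,\partial_0X).
\end{equation}

\subsection{Approximate boost invariance}

For an observable localized in $]-T,T[$, formula (\ref{comm}) suggests that $\partial_\gamma X$ has size $T$. Its expectation value is much smaller.

\begin{proposition}\label{boost}
For $T\ge1$ and $X\in\cA_\infty\cap\cR_T$,
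\[
|\omega(\partial_\gamma X)|\le CT^{1/2}\bigl(\|X\Omega\|+\|X^*\Omega\|\bigr)+C\e^{-m_\beta T/2}\|X\| ,
\]
where $C$ depends only on $m$, $P$ and $\beta$.
\end{proposition}

\begin{proof}
The state $\omega^v=\omega\circ\gamma_{-v}$ is a translation invariant $b(v)$-KMS state, where $b(v)=\beta(\cosh v,\sinh v)$. For $|v|\le1/2$ we have $b(v)\in\mathbb B$.

\emph{Step 1: comparison on the scale $v^{-2}$.} Let $v=1/(2k)$ with $k\in\mathbb N$, and $r=4v^{-2}$. For $0\le j\le k$ choose an approximant $\psi_j$ of $\omega^{jv}$ on $]-r-5,r+5[$. The first differences of $j\mapsto b(jv)$ are $O(v)$, the second differences are $O(v^2)$, and $|\bq(\psi_j)|\le Cr$. Summation by parts gives
\[
\sum_{j=0}^{k-1}\bigl(b(jv)-b((j+1)v)\bigr)\cdot\bigl(\bq(\psi_{j+1})-\bq(\psi_j)\bigr)=O(rv).
\]
So one of the $k$ terms is at most $Crv^2=4C$.

For this $j$, apply Proposition \ref{exchange} to $\psi_j$, $\psi_{j+1}$ and $B=\gamma_{jv}(E)$, where $E$ is a projection in $\cR_{r/2}$. We have $\omega^{jv}(B)=\omega(E)$ and $\omega^{(j+1)v}(B)=\omega^v(E)$. The approximants can be taken arbitrarily close to the states, and therefore
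\[
\omega^v(E)^{1/2}\le C\e^{2\Lambda}\omega(E)^{1/2}+C\Lambda^{-1/2}.
\]
Fix $\Lambda$ such that the last term is at most $1/2$. We obtain $c>0$, independent of $v$, with
\begin{equation}\label{test}
\omega(E)+\omega^v(1-E)\ge c\qquad\text{for all projections }E\in\cR_{2v^{-2}} .
\end{equation}

\emph{Step 2: averaging.} It suffices to treat $X=X^*$. For small $v$, the average
\[
\overline X=v^2\int_0^{v^{-2}}\alpha_x(X)\,\dd x
\]
belongs to $\cR_{2v^{-2}}$. For $w\in\{0,v\}$, its mean in the state $\omega^w$ is $\omega^w(X)$, and its variance is at most $v^2\Sigma(w)$, where
\[
\Sigma(w)=\int\bigl|\omega^w(X\alpha_x(X))-\omega^w(X)^2\bigr|\,\dd x .
\]
Put $y=|\omega^v(X)-\omega(X)|$. Let $E$ be the spectral projection on which $|\overline X-\omega(X)|\ge y/2$. Chebyshev's inequality and (\ref{test}) give
\[
c\,y^2\le4v^2\bigl(\Sigma(0)+\Sigma(v)\bigr).
\]

The operators $\gamma_{-v}(X)$ and $\gamma_{-v}\alpha_x(X)$ are localized at a distance of at least $\e^{-v}|x|-4T$. So $\Sigma(v)\to\Sigma(0)$ as $v\to0$, by Theorem \ref{cluster} and dominated convergence. Dividing by $v^2$, we get $|\omega(\partial_\gamma X)|^2\le C\,\Sigma(0)$. Splitting the integral at $|x|=3T$ gives
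\[
\Sigma(0)\le6T\|X\Omega\|^2+2m_\beta^{-1}\e^{-m_\beta T}\|X\|^2 ,
\]
which completes the proof.
\end{proof}

\subsection{Spatial averages}

From now on $A,B\in\cA_\infty$ are selfadjoint with $\omega(A)=\omega(B)=0$, and constants may depend on them. For $\ell\ge1$ put $A_\ell=\ell^{-1}\int_0^\ell\alpha_x(A)\,\dd x$. Theorem \ref{cluster}, formula (\ref{comm}) and $\omega(\partial_0A)=0$ imply
\begin{equation}\label{avg}
\|A_\ell\Omega\|+\|(\partial_0A_\ell)\Omega\|\le C\ell^{-1/2},\qquad\|(\partial_\gamma A_\ell)\Omega\|\le C\ell^{1/2}.
\end{equation}
The same bounds hold for $B$.

\begin{lemma}\label{product}
For $0<a<1/2$ we have $\|A_\ell\,\tau_{(t,x)}(B_\ell)\Omega\|\le C_a\,\ell^{-1+2a}$, uniformly in $(t,x)\in\rr^2$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Put $k=\lceil\ell^{1-a}\rceil$, $s=\ell/k$ and
\[
S=k^{-1}\sum_{j=0}^{k-1}\alpha_{js}(A).
\]
Since $A_\ell$ is an average of translates of $S$, it suffices to bound $\|SY\Omega\|$ for $Y=\tau_{(t,x)}(B_\ell)$.

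The summands of $S$ commute. In the expansion of $\omega(S^{2p})$, a product in which some index occurs only once has expectation at most $C^p\e^{-m_\beta s}$ in modulus, by two applications of Theorem \ref{cluster}. There are at most $k^pp^{2p}$ other products. Thus
\[
\omega(S^{2p})\le(Cp^2/k)^p+C^p\e^{-m_\beta s}.
\]
Let $E$ be the spectral projection on which $|S|>sk^{-1/2}$. Taking $p=\lceil s^{1/2}\rceil$, we find $\|E\Omega\|\le\exp(-s^{1/2})$ for large $\ell$.

For each $q\in\mathbb N$, the norm $\|K^qY\Omega\|$ is bounded uniformly in $\ell,t,x$. Lemma \ref{modular} with $\Lambda=s^{1/4}$ therefore gives $\|EY\Omega\|\le C/\ell$. Hence
\[
\|SY\Omega\|\le sk^{-1/2}\|Y\Omega\|+\|A\|\,\|EY\Omega\|\le C\ell^{-1+2a}.\qedhere
\]
\end{proof}

\subsection{Decay in time and spectrum of the Liouvillean}

\begin{theorem}[Return to equilibrium]\label{return}
Let $P$ be bounded from below with $\deg P\ge4$, and let $\beta>0$.
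\begin{itemize}
\item[\rm(i)] For $A,B\in\cA_\infty$ and $\kappa<1/2$ there is a constant $C$ such that
\[
|\omega_\beta(A\tau_t(B))-\omega_\beta(A)\omega_\beta(B)|\le C(1+|t|)^{-\kappa}.
\]
\item[\rm(ii)] The spectrum of $L$ on $\{\Omega\}^\perp$ is purely absolutely continuous.
\item[\rm(iii)] For every normal state $\psi$ on $\cM$ and every $B\in\cM$,
\[
\lim_{|t|\to\infty}\psi(\e^{\ii tL}B\e^{-\ii tL})=(\Omega,B\Omega).
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) We may take $A,B$ selfadjoint with expectation zero, $|t|\ge1$, and $\kappa=1/2-a$ with $0<a<1/2$. Put
\[
c_\ell(x)=\omega(X),\qquad X=A_\ell\,\tau_{(t,x)}(B_\ell).
\]
Let $1\le\ell\le|t|^{1/2}$ and $|x|\le\ell$. Then $X\in\cR_{C|t|}$. By (\ref{comm}),
\[
t\,c_\ell'(x)=\omega(\partial_\gamma X)-\omega\bigl((\partial_\gamma A_\ell)\,\tau_{(t,x)}(B_\ell)\bigr)-\omega\bigl(A_\ell\,\tau_{(t,x)}(\partial_\gamma B_\ell+x\,\partial_0B_\ell)\bigr).
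\]
The last two terms are bounded, by (\ref{avg}). Lemma \ref{product} applies both to $X\Omega$ and, with $A$ and $B$ interchanged, to $X^*\Omega$. So Proposition \ref{boost} gives
\[
|c_\ell'(x)|\le C|t|^{-1/2}\ell^{-1+2a}.
\]
Since $c_{2\ell}(0)=\frac14\bigl(c_\ell(-\ell)+2c_\ell(0)+c_\ell(\ell)\bigr)$, it follows that
\[
|c_{2\ell}(0)-c_\ell(0)|\le C|t|^{-1/2}\ell^{2a}.
\]

The same computation without averages shows that $\partial_x\omega(A\tau_{(t,x)}(B))=O(|t|^{-1/2})$ for $|x|\le1$. Hence $|c_1(0)-\omega(A\tau_t(B))|\le C|t|^{-1/2}$. Finally $|c_\ell(0)|\le C/\ell$ for all $\ell$, by (\ref{avg}). Summing over the dyadic values $\ell\le|t|^{1/2}$ proves (i).

(ii) Let $B\in\cA_\infty$ be selfadjoint with $\omega(B)=0$. Put $A=\partial_1B$ and $g(t)=(A\Omega,\e^{\ii tL}A\Omega)$. We show that $g\in L^2(\rr)$.

Let $T$ be large, and let $f$ be supported in $\{T\le|t|\le2T\}$ with $\|f\|_2=1$. Set
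\[
B_f=\int f(t)\tau_t(B)\,\dd t,\qquad X=AB_f\in\cA_\infty\cap\cR_{3T}.
\]
Then $\|B_f\|\le CT^{1/2}$. Part (i) with $\kappa=1/4$ and Young's inequality give
\[
\|B_f\Omega\|+\|B_f^*\Omega\|\le CT^{3/8}.
\]
Hence $\|X\Omega\|\le CT^{3/8}$. Since $A\Omega\in\mathcal D(K)$, Lemma \ref{modular} with $\Lambda=(\log T)/32$ gives
\[
\|X^*\Omega\|=\|B_f^*A\Omega\|\le CT^{7/16}+CT^{1/2}/\log T .
\]
Proposition \ref{boost} now yields $|\omega(\partial_\gamma X)|\le CT/\log T$. On the other hand, by (\ref{comm}),
\[
\omega(\partial_\gamma X)=\int f(t)\,t\,g(t)\,\dd t+O(T^{1/2}).
\]
Taking the supremum over $f$, we obtain
\[
\int_{T\le|t|\le2T}|g(t)|^2\,\dd t\le C(\log T)^{-2}.
\]
This is summable over $T=2^j$. So $g\in L^2$, and the spectral measure of $L$ in the vector $(\partial_1B)\Omega$ is absolutely continuous.

Let $\xi$ be orthogonal to all these vectors. Then $x\mapsto(\xi,\alpha_x(B)\Omega)$ is constant for each such $B$. By (\ref{avg}) the constant is zero. Hence $\xi\in\mathbb C\Omega$, which proves (ii).

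(iii) By (ii) and the Riemann--Lebesgue lemma, $\e^{\ii tL}$ converges weakly to the projection onto $\Omega$. For $A'\in\cM'$ it follows that
\[
(A'\Omega,\e^{\ii tL}B\e^{-\ii tL}A'\Omega)=(A'^*A'\Omega,\e^{\ii tL}B\Omega)\longrightarrow\|A'\Omega\|^2(\Omega,B\Omega).
\]
Since $\Omega$ is separating for $\cM$, the states induced by unit vectors $A'\Omega$ are norm dense in the set of normal states.
\end{proof}

\appendix

\section{Estimates on Wick polynomials}\label{sA}

The arguments in this appendix are standard. We include them because we need the dependence of the constants on the data.

\begin{lemma}\label{quad}
\leavevmode
\begin{itemize}
\item[\rm(i)] If $q$ is admissible and $\|q\|\le\gamma$, then $\pm\wick q\le3\gamma H_0+(m\gamma)^{-1}\|q\|_{\rm HS}^2$.
\item[\rm(ii)] If $q=e(f)$ or $q=p(f)$, then $\|q\|\le\|f\|_\infty$ and $\|q\|_{\rm HS}\le C\|f'\|_{H^2}$.
\end{itemize}
\end{lemma}

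\begin{proof}
(i) Varying the phase of $z$ gives $|(z,hz)|+|(z,w\bar z)|\le\gamma(z,\epsilon z)$. Hence $\pm\dd\Gamma(h)\le\gamma H_0$ and, by polarization, $\|\epsilon^{-1/2}w\epsilon^{-1/2}\|\le\gamma$. In a unit vector $\chi$, the modulus of the pair term is at most
\[
\|\epsilon^{1/2}a\chi\|\,\|\epsilon^{-1/2}wa^*\chi\|\le\|H_0^{1/2}\chi\|\bigl(\gamma\|H_0^{1/2}\chi\|+m^{-1/2}\|w\|_{\rm HS}\bigr).
\]
Here the norms on the left are those of Fock space valued $L^2$-functions, and we have used the commutation relations. This implies (i).

(ii) The first bound is clear. Write $\epsilon_i=\epsilon(k_i)$ and $k=k_1+k_2$. Up to constants, the pair kernels are $\hat f(k)(\epsilon_1\epsilon_2)^{-1/2}$ times
\[
\epsilon_1\epsilon_2+k_1k_2-m^2=\tfrac12\bigl(k^2-(\epsilon_1-\epsilon_2)^2\bigr)\qquad\text{and}\qquad\epsilon_1\epsilon_2\Bigl(\frac{k_1}{\epsilon_1}+\frac{k_2}{\epsilon_2}\Bigr),
\]
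respectively. Both factors are $O(|k|\langle k\rangle^2)$. For the second, apply the mean value theorem to $p/\epsilon(p)$ between $k_1$ and $-k_2$. Its derivative is $m^2\epsilon(p)^{-3}$, and $\epsilon_i\le C\langle k\rangle\epsilon(p)$ there. Finally $\int(\epsilon_1\epsilon_2)^{-1}\dd k_1$ is bounded uniformly in $k$.
\end{proof}

\begin{lemma}\label{nelson}
Let $F$ be a potential with coefficients bounded by $\Gamma\ge1$. Assume that its part of degree $2n$ is at least $\frac12\sum_i\int_{I_0}\phi_i^{2n}$. Then $H_0+\wick F\ge-C\Gamma^\nu$, where $C$ and $\nu$ depend only on $m$, $n$ and the number of terms of $F$.
\end{lemma}

\begin{proof}
We follow Nelson's method \cite[Chapter V]{Si}, and regard $V=\wick F$ as a function on the Gaussian space of the time-zero field. For $j\ge1$ let $V_j=\wick{F(\zeta_\eta*\phi)}$ with $\eta=\e^{-j\Gamma}$.

Undoing the Wick ordering produces contractions of size $O(j\Gamma)$ and does not change the part of top degree. Let $y$ be the norm of $\zeta_\eta*\phi$ in $L^{2n}(I_0)$. The inequalities of H\"older and Young give
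\[
V_j\ge\tfrac12y^{2n}-C\Gamma(j\Gamma)^n(1+y^{2n-1})\ge1-C(j\Gamma)^\nu .
\]
The measures in $F$ have Fourier transforms bounded by $1$, so the kernels of $V-V_j$ are dominated by those arising from ordinary Wick powers. Hence $\|V-V_j\|_2\le C\Gamma\eta^{2c}\le C\e^{-cj\Gamma}$ for some $c>0$. By hypercontractivity,
\[
\mathrm{Prob}\{V\le-C(j\Gamma)^\nu\}\le\mathrm{Prob}\{|V-V_j|\ge1\}\le C\exp\bigl(-c'\e^{cj\Gamma/n}\bigr).
\]
Summing over $j$, we find $\log\int\e^{-2V/m}\le C\Gamma^\nu$. The logarithmic Sobolev inequality \cite{Gr} gives $H_0+V\ge mN+V\ge-\frac m2\log\int\e^{-2V/m}$.
\end{proof}

\begin{lemma}\label{local}
Let $F$ be a test polynomial, or a translate of one, which depends only on the data in a compact subset of $I$. For tame $\rho$, the number $\rho(\wick F)$ depends only on the restriction of $\rho$ to $\cR(I)^{\otimes d}$.
\end{lemma}

\begin{proof}
Let $F_\eta=F(\zeta_\eta*\phi,\zeta_\eta*\pi)$. For small $\eta$ this is a polynomial in $\phi,\pi$ whose kernels are smooth and compactly supported in powers of $I$. So $\rho(\wick{F_\eta})$ is determined by the moments of the fields in $I$.

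In momentum space, the passage from $F$ to $F_\eta$ multiplies the kernels by $\hat\zeta(\eta k)$ in each variable. As $\eta\to0$, the square integrable kernels converge in $L^2$, and $\epsilon^{-1/2}h\epsilon^{-1/2}$ converges strongly and boundedly. Since $\rho$ is tame, $\rho(\wick{F_\eta})\to\rho(\wick F)$.
\end{proof}

\section{A lemma from modular theory}\label{sB}

\begin{lemma}\label{modular}
Let $\Omega$ be cyclic and separating for a von Neumann algebra $\cM$, with modular operator $\e^{-K}$. There is a numerical constant $C$ such that, for $B,Y\in\cM$ and $\Lambda\ge1$,
\[
\|BY\Omega\|\le C\e^{2\Lambda}\|Y\|\,\|B\Omega\|+\|B\|\,\|1_{\{|K|\ge\Lambda\}}Y\Omega\| .
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_0^\infty(]-2,2[)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The Fourier transform of $f(s)=\e^{s/2}\chi(s/\Lambda)$ has $L^1$-norm at most $C\e^{2\Lambda}$. Averaging $Y$ over the modular group, we obtain $Y_1\in\cM$ with $Y_1\Omega=f(K)Y\Omega$ and $\|Y_1\|\le C\e^{2\Lambda}\|Y\|$. If $J$ is the modular conjugation, then
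\[
\chi(K/\Lambda)Y\Omega=\e^{-K/2}Y_1\Omega=JY_1^*J\,\Omega .
\]
Since $JY_1^*J$ commutes with $B$, this part of $Y\Omega$ contributes the first term. The remaining part contributes the second.
\end{proof}

\end{document}
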